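# The Kodaira dimension of spaces of rational curves on hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbf P^n$ be a general hypersurface of degree $d\le n-3$. We prove that the space $R_e(X)$ of rational curves of degree $e$ is not uniruled, for every $e$, when $d^2+d\ge 2n+2$. This is the sharp bound anticipated by Starr and Beheshti. We also prove that the Kontsevich spaces of $X$ have canonical singularities in all degrees when $n\ge 4d+O(\sqrt d)$. For $n\ge 68$ and $3\le d\le n-2$, these methods determine the Kodaira dimension of every $R_e(X)$.

## 1. Introduction

We work over $\mathbf C$. Let $X\subset \mathbf P^n$ be a smooth hypersurface of degree $d\ge3$, and put $\iota=n+1-d$. Let $R_e(X)$ be the closure in the Hilbert scheme of the locus of smooth rational curves of degree $e$. A component is *sweeping* if its general curve has globally generated normal bundle. Write $\overline{\mathcal M}_e(X)$ for the stack of unpointed genus zero stable maps of degree $e$, and $\overline M_e(X)$ for its coarse space.

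"General" refers to a dense open set of hypersurfaces, which may depend on $e$. For general $X$ with $d\le n-2$, Riedl and Yang [RY] proved that $\overline{\mathcal M}_e(X)$ is irreducible of the expected dimension. In that case $R_e(X)$ is irreducible, sweeping, and birational to $\overline M_e(X)$.

### Previous results

* For general $X$, the space $R_e(X)$ is rationally connected if $d^2\le n$ (de Jong–Starr [dJS1], after Harris–Starr [HS]).
* Beheshti [B] proved that sweeping components are not uniruled if $(n+1)/2\le d\le n-3$, for every smooth $X$ and every $e$. For general $X$ she also proved non-uniruledness when $d\gtrsim e\sqrt n$. She suggested that $d^2+d\ge2n+2$ should suffice for all $e$.
* Beheshti and Riedl [BR] showed that for very general $X$ and $d\gtrsim e\sqrt n$, no rational curve in $\overline{\mathcal M}_e(X)$ meets the locus of smooth embedded curves. They also constructed holomorphic $(n-3)$-forms for $(n+1)/2\le d\le n-2$, and raised the question of pluricanonical forms.
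* Starr [S] computed the canonical class of $\overline{\mathcal M}_e(X)$. He proved that this stack has canonical singularities for general $X$ when $d+e\le n$. He reduced the analogous statement for the coarse space, and hence general type in many of these cases, to inversion of adjunction.
* Glas [G] and Glas–Hase-Liu [GH] obtained canonical and terminal singularities for spaces of maps with smooth domain. They allow every smooth $X$, but need $n$ exponentially large in $d$.

Thus for fixed $d\le n/2$, non-uniruledness was known for only finitely many $e$.

### New results

**Theorem A.** *Let $n\ge68$, $3\le d\le n-2$ and $e\ge1$, and let $X$ be general. Put*
$$\mu=d(de+1)-(n+1)(e+1).$$
*Then $R_e(X)$ is uniruled if $\mu<0$, has Kodaira dimension $0$ if $\mu=0$, and is of general type if $\mu>0$.*

Theorem A follows from the next two theorems, whose proofs are independent of each other.

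**Theorem B.** *Let $e\ge1$.*

1. *If $X$ is general, $d\le n-3$ and $d^2+d\ge2n+2$, then $R_e(X)$ is not uniruled.*
2. *If $X$ is general, $d\le n-2$, $d^2+d>2n+2$, and either $n\ge21$ or $d\le n-7$, then $R_e(X)$ is of general type.*
3. *If $X$ is any smooth hypersurface with $(n+1)/2<d\le n-5$, then every sweeping component of $R_e(X)$ is of general type.*

The bound $d^2+d\ge 2n+2$ is the best possible bound independent of $e$: when it fails, $R_1(X)$ is Fano.

**Theorem C.** *Let $d\ge3$ and $\tau=n-4d-3$. Assume*
$$\tau>0,\qquad \tau(\tau-5)>26d+22. \tag{$\star$}$$
*For every $e\ge1$ and general $X$, both $\overline{\mathcal M}_e(X)$ and $\overline M_e(X)$ have canonical singularities, and the conclusion of Theorem A holds.*

Condition $(\star)$ holds if $n\ge5d+14$, and also if $n\ge 4d+6\sqrt d+8$. We do not treat $d=n-1$ or $d=n$. For $3\le d\le n-2$, the exact Kodaira dimension is left open for finitely many pairs $(d,n)$, all with $n\le67$.

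As in [B], Theorem B is proved by studying the normal sheaf of a ruled surface in $X$. The new point is to bound the contribution of obstructed fibres, rather than twisting until it vanishes. Theorem C rests on a lower bound, linear in $e$, for the ranks of the Hessians of the equations of the space of maps. Both proofs use the idea of Clemens, Ein and Voisin that a configuration on a general hypersurface must deform with the hypersurface (see [C], [V]).

**Notation.** Let $W=\mathbf C^{n+1}$ and $X=\{F=0\}$. Write $F_i$ and $F_{ij}$ for the partial derivatives of $F$. Let $V_a=\mathbf C[s,t]_a$. Put
$$\widehat T=\ker\big(dF:W\otimes\mathcal O_X(1)\to\mathcal O_X(d)\big),\qquad\text{so that}\quad T_X=\widehat T/\mathcal O_X .$$

## 2. An inequality for ruled surfaces

Fix $e$. Call an integer $k\ge1$ *admissible* if $h^*(T_X(k))$ is globally generated for every $h:\mathbf P^1\to X$ of degree at most $e$. The following lemma is known ([C], [V], [B]).

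**Lemma 2.1.** *The integer $d-2$ is admissible for every smooth $X$. For general $X$, every $k\ge1$ is admissible.*

*Proof.* The Koszul map $\bigwedge^2W\otimes\mathcal O_X(2-d)\to\widehat T$ is surjective. This gives the first claim.

For the second, stratify the variety of pairs $(F,h)$ by smooth subvarieties. By generic smoothness, if $F$ is general then $h$ deforms along every first-order deformation of $F$. With $L=h^*\mathcal O(1)$, this says that the evaluation map $\mathrm{Sym}^dW^*\otimes\mathcal O\to L^d$ factors through $dF$. So $h^*\widehat T$ is a direct summand of the kernel of
$$(W\otimes L)\oplus(\mathrm{Sym}^dW^*\otimes\mathcal O)\to L^d .$$
This kernel is an extension of $W\otimes L$ by $h^*M_d$, where $M_d=\ker(\mathrm{Sym}^dW^*\otimes \mathcal O_{\mathbf P^n}\to\mathcal O(d))$. Finally, $M_d(1)$ is globally generated, being a quotient of $\mathrm{Sym}^{d-1}W^*\otimes\Omega_{\mathbf P^n}(2)$. ∎

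Let $\pi:S\to B$ be a morphism from a smooth projective surface to a smooth curve, with general fibre $\mathbf P^1$. A sheaf $\mathcal F$ that is generated by $\pi_*\mathcal F$ has $R^1\pi_*\mathcal F=0$, because $R^1\pi_*\mathcal O_S=0$.

**Lemma 2.2.** *Let $H$ be a nef divisor of degree $e$ on the fibres. Let $E$ be a vector bundle on $S$ that is globally generated on every component of every fibre. If $\mathcal T$ is a quotient of $E$ supported on finitely many fibres, then $\chi(\mathcal T)\ge c_1(\mathcal T)\cdot H/e$.*

*Proof.* We first show that $\pi_*E$ generates $E$, using Laufer's computation sequences. Let $C$ be a fibre, and let $D_1=\Gamma_1$ be any of its components. If $0<D_l<C$, then $D_l\cdot(C-D_l)=-D_l^2>0$. Choose a component $\Gamma_{l+1}\le C-D_l$ with $D_l\cdot\Gamma_{l+1}>0$, and put $D_{l+1}=D_l+\Gamma_{l+1}$. The process ends at $C$.

We have $\chi(\mathcal O_{D_l})\ge1$, since $H^1(\mathcal O_{D_l})=0$. Also
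$$\chi(\mathcal O_{D_{l+1}})=\chi(\mathcal O_{D_l})+1-D_l\cdot\Gamma_{l+1},\qquad \chi(\mathcal O_{D_1})=1 .$$
Hence $D_l\cdot\Gamma_{l+1}=1$ for all $l$. So the kernel of $E|_C\to E|_{\Gamma_1}$ is filtered by the sheaves $E|_{\Gamma_l}(-1)$, which have no $H^1$. Thus $H^1(E|_C)=0$, and $H^0(E|_C)\to H^0(E|_{\Gamma_1})$ is onto. Since $\Gamma_1$ was arbitrary, base change shows that $\pi_*E$ generates $E$.

It follows that $\pi_*\mathcal T$ generates $\mathcal T$ and has length $\chi(\mathcal T)$. A composition series of $\pi_*\mathcal T$ generates a filtration of $\mathcal T$ with $\chi(\mathcal T)$ steps. Each graded piece is a quotient of the structure sheaf of a fibre, so it has $c_1\cdot H\le e$. ∎

Now let $R$ be a sweeping component of $R_e(X)$. Write the normal bundle of its general curve as
$$\bigoplus_{l=1}^{n-2}\mathcal O(a_l),\qquad 0\le a_1\le\dots\le a_{n-2},\qquad \sum a_l=\iota e-2 .$$
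Let $Y\to R$ be a projective resolution. Let $U$ be a resolution of the universal curve over $Y$ that is an isomorphism over its smooth locus. Let $\mathcal H$ be the class on $Y$ of curves meeting a codimension two linear space. It is pulled back from an ample class on the Chow variety, so it is nef and big.

A *test curve* is a map $\nu:B\to Y$ from a smooth connected projective curve such that:

* $B\times_YU$ is a smooth irreducible surface;
* $\nu(B)$ meets the open set where $Y\to R$ is an isomorphism and the curves are smooth with the above normal bundle.

For $x\in\mathbf R$ with fractional part $\{x\}$, put $\langle x\rangle=\{x\}(1-\{x\})$. Fix an admissible $k$, and set
$$m=ke-1,\qquad \kappa=\tfrac12(d^2-n-1-k\iota).$$
For $p\in\{\frac1e,\dots,\frac{e-1}e\}$, define
$$\psi(a,p)=1-\frac{\langle(a+1)p\rangle}{(a+1)p(1-p)},\qquad G(p)=\sum_l\psi(a_l,p),$$
$$\eta(p)=\tfrac12\,p(1-p)\big(\iota e+m(G(p)-2)\big)-2 .$$

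**Proposition 2.3.** *Let $\nu:B\to Y$ be a test curve and $\mathcal V=\nu^*T_Y$. There are quotient bundles $\mathcal V_l$ of $\mathcal V$, numbers $\epsilon_l\ge0$ with $\sum\epsilon_l\le1$, an integer $\delta\ge 0$, and $p_1,\dots,p_\delta\in\{\frac1e,\dots,\frac{e-1}e\}$, such that*
$$\deg\mathcal V+m\sum_l\epsilon_l\deg\mathcal V_l\ \le\ -\kappa\,\mathcal H\cdot B-\sum_{j=1}^\delta\eta(p_j).\tag{1}$$
*If $e=2$, then moreover $\delta\le3\,\mathcal H\cdot B$.*

*Proof.* **Step 1: the surface.** Start with $\widetilde S=B\times_YU$. Successively blow down the $(-1)$-curves in fibres that are contracted by the map to $X$. We obtain $\sigma:\widetilde S\to S$, together with morphisms $\pi:S\to B$ and $f:S\to X$. Put $H=f^*\mathcal O(1)$ and $K=K_{S/B}$. Then $H^2=\mathcal H\cdot B$. Define $\mathcal N$ by
$$0\to T_S\to\pi^*T_B\oplus f^*T_X\to\mathcal N\to0,\tag{2}$$
and define $\widetilde{\mathcal N}$ on $\widetilde S$ in the same way.

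Since $\widetilde S$ is smooth of the expected dimension, we have an exact sequence on $\widetilde S$ (pullbacks omitted)
$$0\to T_{\widetilde S}\to T_B\oplus T_U\to\mathcal V\to0 .$$
The differential of $U\to X$ therefore induces maps $\mathcal V\to\widetilde{\mathcal N}\to\sigma^*\mathcal N$. By (2), $\sigma_*\sigma^*\mathcal N=\mathcal N$. So we get a map $\pi^*\mathcal V\to\mathcal N$. On a general fibre $C$ it is, up to sign, the evaluation map $H^0(N_{C/X})\otimes\mathcal O_C\to N_{C/X}$. Let $\mathcal N'$ be its image. Then $\mathcal T=\mathcal N/\mathcal N'$ is supported on finitely many fibres.

**Step 2: intersection numbers.** Write $S$ as a $\delta$-fold blow-up of a $\mathbf P^1$-bundle over $B$. Let $E_1,\dots,E_\delta$ be the total transforms of the exceptional curves, and put $p_j=H\cdot E_j/e$.

Both $E_j$ and $C-E_j$ are numerically equivalent to effective divisors in a reducible fibre, and both have $K$-degree $-1$. So each of these divisors contains a $(-1)$-curve, on which $H$ is positive by construction. Hence $1\le ep_j\le e-1$.

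We have $K^2=-\delta$. If a $\mathbf Q$-divisor $D$ satisfies $D\cdot C=0$, then $D^2=-\sum_j(D\cdot E_j)^2$. Taking $D=H/e+K/2$ gives
$$\Theta:=\frac{H^2}{e^2}+\frac{H\cdot K}{e}=\sum_jp_j(1-p_j).\tag{3}$$

For a coherent sheaf $\mathcal F$, put $\lambda(\mathcal F)=\deg\pi_*\mathcal F-\deg R^1\pi_*\mathcal F$, counting torsion by its length. Riemann–Roch gives $\lambda(\mathcal F)=\mathrm{ch}_2(\mathcal F)-\frac12c_1(\mathcal F)\cdot K$. Since $\mathrm{ch}_2(T_S)=-3\delta/2$, sequence (2) gives
$$c_1(\mathcal N)=\iota H+K,\qquad \lambda(\mathcal N)=\frac{n+1-d^2}{2}H^2-\frac\iota2H\cdot K+2\delta.\tag{4}$$

Next let $L$ be an integral divisor with $L\cdot C=a\ge0$. Put $b=a+1$ and $D=L-K/2-bH/e$. Since $L\cdot E_j$ is an integer,
$$(D\cdot E_j)^2=(L\cdot E_j+\tfrac12-bp_j)^2\ge\tfrac14-\langle bp_j\rangle .$$
Expand $2\lambda(\mathcal O(L))=(D+bH/e)^2+\delta/4$ and use (3). This gives
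$$\frac{\lambda(\mathcal O(L))}{a+1}\le\frac{L\cdot H}{e}-\frac{aH^2}{2e^2}-\frac12\sum_jp_j(1-p_j)\,\psi(a,p_j).\tag{5}$$

**Step 3: two estimates.** We have $R^1\pi_*\mathcal N'=0$, and $\mathcal V\to\pi_*\mathcal N'$ is generically an isomorphism. So $\deg\mathcal V\le\lambda(\mathcal N')=\lambda(\mathcal N)-\chi(\mathcal T)$. Since $k$ is admissible, Lemma 2.2 applies to $\mathcal T(kH)$. It gives $\chi(\mathcal T)+k\,c_1(\mathcal T)\cdot H\ge c_1(\mathcal T)\cdot H/e$. Therefore
$$\deg\mathcal V\le\lambda(\mathcal N)+\frac me\,c_1(\mathcal T)\cdot H.\tag{6}$$

By Tsen's theorem the generic fibre of $\pi$ is a projective line. Split $\mathcal N'$ on it as $\bigoplus\mathcal O(a_l)$. Let $\mathcal Q_l$ be the torsion-free quotient of $\mathcal N'$ corresponding to the first $l$ summands, and let $\mathcal V_l$ be the image of $\mathcal V\to\pi_*\mathcal Q_l$.

The kernel of $\mathcal Q_l\to\mathcal Q_{l-1}$ has finite colength in a line bundle $\mathcal O(L_l)$ with $L_l\cdot C=a_l$. Also $R^1\pi_*\mathcal Q_l=0$, and $\mathcal V_l$ has full rank in $\pi_*\mathcal Q_l$. Hence
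$$\deg\mathcal V_l\le\lambda(\mathcal Q_l)\le\sum_{i\le l}\lambda(\mathcal O(L_i)).$$
Since $\mathcal Q_{n-2}$ is $\mathcal N'$ modulo torsion and $H$ is nef,
$$\sum_l L_l\cdot H\le(\iota H+K-c_1(\mathcal T))\cdot H .$$

Put $\epsilon_l=\frac1{a_l+1}-\frac1{a_{l+1}+1}$ for $l<n-2$, and $\epsilon_{n-2}=\frac1{a_{n-2}+1}$. These are nonnegative and have sum $1/(a_1+1)\le1$. Summation by parts and (5) give
$$\sum_l\epsilon_l\deg\mathcal V_l\le\sum_l\frac{\lambda(\mathcal O(L_l))}{a_l+1}\le\frac{\iota H^2}{2e}+\Theta-\frac{c_1(\mathcal T)\cdot H}{e}-\frac12\sum_jp_j(1-p_j)G(p_j).\tag{7}$$

Add $m$ times (7) to (6). The terms involving $\mathcal T$ cancel. Substituting (4) and $H\cdot K=e\Theta-H^2/e$ yields (1).

Finally, suppose $e=2$. Conics are linearly normal, so linear forms generically generate $\pi_*\mathcal O(H)$. Thus $0\le\lambda(\mathcal O(H))=(3H^2-\delta)/4$. ∎

**Corollary 2.4.** *Suppose $\eta(p)\ge0$ for all $p\in\{\frac1e,\dots,\frac{e-1}e\}$; this is vacuous for $e=1$. If $\kappa\ge0$, then $R$ is not uniruled. If $\kappa>0$, then $R$ is of general type.*

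*Proof.* The map $U\to Y$ is flat outside codimension two. Suppose $Y$ is uniruled. A general free rational curve avoids the non-flat locus, and it is a test curve by generic smoothness. For this curve, $\mathcal V$ is globally generated of positive degree. So the left side of (1) is positive, while the right side is not. This is a contradiction.

Now let $\kappa>0$. By [BDPP], $K_Y$ is pseudoeffective. Put $N=\dim Y$, and choose an ample $\mathbf Q$-divisor $A$ with $\mathcal H-A$ effective. For rational $\varepsilon>0$, the big divisor $K_Y+\varepsilon A$ has an ample model [BCHM]. This is a birational contraction $Y\dashrightarrow Y'$ to a normal projective variety, on which the pushforward $P$ of $K_Y+\varepsilon A$ is ample and satisfies $P^N=\mathrm{vol}(K_Y+\varepsilon A)$.

Let $B\subset Y'$ be a general complete intersection curve of high multiples of $P$. It lies in an open set on which $Y'\dashrightarrow Y$ is an open immersion, and it is a test curve by Bertini's theorem. Since $Y'$ is not uniruled, Miyaoka's generic semipositivity theorem [Mi] says that $\mathcal V^\vee$ is nef. Hence $\deg\mathcal V\le0$ and $\deg\mathcal V_l\ge\deg\mathcal V$. With $c=\kappa/(1+m)$, inequality (1) gives
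$$K_Y\cdot B\ge c\,\mathcal H\cdot B\ge c\,A\cdot B .$$
On a common resolution of $Y$ and $Y'$, the Khovanskii–Teissier inequality now gives
$$P^N\ge c\,A\cdot P^{N-1}\ge c\,(A^N)^{1/N}(P^N)^{(N-1)/N}.$$
So $\mathrm{vol}(K_Y+\varepsilon A)\ge c^NA^N$ for all $\varepsilon$. By continuity of the volume, $K_Y$ is big. ∎

## 3. Proof of Theorem B

We must check that $\eta\ge0$ when $e\ge2$. Since $p(1-p)\ge(e-1)/e^2$, it is enough to prove
$$(\iota-4)e+m(G(p)-2)\ge\frac{4e}{e-1}.\tag{8}$$

**Lemma 3.1.** *We have $\psi(a,p)\ge a/(e-1)$ for $0\le a\le e-1$, and $\psi(a,p)\ge2/3$ for $a\ge e$. Moreover $G(p)\ge\frac23(\iota-2)$.*

*Proof.* Suppose $b=a+1\le e$. Draw $b$ objects without replacement from $e$ objects, of which $pe$ are marked. The number of marked objects drawn has mean $bp$ and variance $bp(1-p)\frac{e-b}{e-1}$. An integer-valued random variable with mean $x$ has variance at least $\langle x\rangle$. This proves the first bound.

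For $a\ge e$, the bound $\langle x\rangle\le\frac14$ gives $\psi\ge1-\frac{e^2}{4(e^2-1)}\ge\frac23$.

Suppose exactly $r$ of the $a_l$ are at least $e$. The bundle $N_{C/\mathbf P^n}\otimes\mathcal O_{\mathbf P^n}(-1)$ is globally generated of degree $2e-2$, so its subsheaves have degree at most $2e-2$. Hence these $r$ numbers have sum at most $(r+2)e-2$, and the remaining ones have sum at least $(\iota-2-r)e$. Therefore
$$G\ge\tfrac23r+\max(0,\iota-2-r)\ge\tfrac23(\iota-2).\qquad∎$$

In particular $G\ge2$ when $\iota\ge5$. So (8) holds for every admissible $k$ in each of the following cases:
$$\iota\ge8;\qquad \iota\ge6\text{ and }e\ge3;\qquad \iota\ge5\text{ and }e\ge5.\tag{9}$$

**Proof of B(3).** Take $k=d-2$. Then $\kappa=\frac12(d-1)(2d-n-1)>0$. Here $d>\iota\ge6$, so by (9) only $e=2$ remains. In that case $m\ge7$ and $G\ge8/3$, which gives (8). Apply Corollary 2.4. ∎

For the other two parts we use a theorem of Coskun and Riedl [CR]: a general Fano hypersurface of degree $d\geq3$ contains a smooth rational curve of each degree $e\le n$ whose normal bundle is balanced, meaning $|a_i-a_j|\le1$ for all $i,j$. For $d\le n-2$, irreducibility [RY] shows that the general curve of each such degree has this property.

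**Lemma 3.2.** *If $X$ is general, $3\le\iota\le n/3$ and $e\ge2$, then $a_l\le e-1$ for all $l$.*

*Proof.* Balancedness gives $a_l\le1$ for $e=2,3$, and $a_l\le2$ for $e=4$. We pass from $e$ to $e+3$.

Take general curves $C_1$ and $C_2$, of degrees $3$ and $e$, through a general point $x$. Since $N_{C_1/X}$ has a positive summand, we may assume their tangent lines at $x$ are distinct. Gluing at $x$ gives an unramified stable map, which is smoothable because both curves are free. Its normal bundle $N$ satisfies $N|_{C_i}\subset N_{C_i/X}(x)$ (see [GHS, §2]).

A section of $N\otimes\mathcal O_X(-1)$ vanishes on $C_1$ for degree reasons. Its restriction to $C_2$ then vanishes at $x$, so it is a section of $N_{C_2/X}\otimes\mathcal O_X(-1)$. It is therefore zero by induction. Semicontinuity and irreducibility finish the proof. ∎

**Proof of B(2).** If $\iota\ge8$, take $k=1$. Then $\kappa=\frac12(d^2+d-2n-2)>0$, and (9) applies.

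Otherwise $3\le\iota\le7\le n/3$, and we take $k=3$. Then $2\kappa\ge d^2-2n-1>0$. For $e\ge2$, Lemmas 3.1 and 3.2 give $G-2\ge\frac{\iota e-2}{e-1}-2\ge\frac e{e-1}$. So the left side of (8) is at least
$$-e+\frac{(3e-1)e}{e-1}=\frac{2e^2}{e-1}\ge\frac{4e}{e-1}.$$
Apply Corollary 2.4. ∎

**Proof of B(1).** For $d\ge(n+1)/2$ this is Beheshti's theorem. So assume $d\le n/2$, and take $k=1$. Then $\kappa\ge0$, $d\ge4$ and $\iota\ge d+1$. The following cases are not covered by (9). In each of them the normal bundle is balanced.

* $e=2$ and $(d,n)=(4,9),(5,10),(5,11)$ or $(6,12)$. The normal bundle is $\mathcal O(1)^{2d-4}\oplus\mathcal O(2)^{n+2-2d}$. So $G\ge6$, and since $\iota\ge6$, (8) holds.
* $(d,n)=(4,8)$ and $e=3$ or $4$. The normal bundle is $\mathcal O(2)^5\oplus\mathcal O(3)$ or $\mathcal O(3)^6$. So $G\ge5$, and (8) holds.
* $(d,n)=(4,8)$ and $e=2$. Here $G=16/3$, $\eta=-1/3$ and $\kappa=1$. Since $\delta\le3\,\mathcal H\cdot B$, the right side of (1) is still nonpositive. This is all that the first paragraph of the proof of Corollary 2.4 uses. ∎

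## 4. The Hessian estimate

For $\beta\in V_D^*$ and $h\in V_a$, define $h\beta\in V_{D-a}^*$ by $(h\beta)(h')=\beta(hh')$. We use the following standard fact.

**(R)** *Two coprime binary forms of degrees $a$ and $b$ generate all forms of degree at least $a+b-1$.*

**Proposition 4.1.** *Assume $(\star)$, and let $F$ be general. Let $g\in W\otimes V_e$ have no zero on $\mathbf P^1$. Let $0\ne\alpha\in V_{de-1}^*$ satisfy $F_i(g)\alpha=0$ for all $i$. Then the symmetric form*
$$(h,\tilde h)\longmapsto\alpha\Big(s\sum_{i,j} F_{ij}(g)h_i\tilde h_j\Big)$$
*on $W\otimes V_{e-1}$ has rank greater than $2de+4$.*

*Proof.* Suppose the rank is at most $2de+4$. Put $\beta=s\alpha\in V_{de-2}^*$. For $0\le a\le2e-2$, let
$$\mathcal K_a=\Big\{h\in W\otimes V_a:\ \sum_jF_{ij}(g)h_j\,\beta=0\ \text{ for all }i\Big\},$$
and let $r(a)$ be its codimension in $W\otimes V_a$.

**Step 1: the kernel is large in half the degree.** The number $r(a)$ is the rank of a pairing between $W\otimes V_a$ and $W\otimes V_{2e-2-a}$. Since $F_{ij}=F_{ji}$, we get $r(a)=r(2e-2-a)$.

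For $0<a<2e-2$ we have
$$s\mathcal K_a+t\mathcal K_a\subset\mathcal K_{a+1},\qquad s\mathcal K_a\cap t\mathcal K_a=st\,\mathcal K_{a-1}.$$
The equality holds because a functional on forms of positive degree that is killed by $s$ and $t$ is zero. So $\dim\mathcal K_a$ is convex and $r$ is concave. By symmetry, $r(a)\le r(e-1)\le2de+4$ for all $a$.

Write $e-1=2u+\epsilon$ with $\epsilon\in\{0,1\}$. Since $e\le2(u+1)$,
$$\dim\mathcal K_u\ge(n+1)(u+1)-2de-4\ge\tau(u+1).$$

**Step 2: products.** Inside the polynomial ring $\mathrm{Sym}\,W\otimes\mathbf C[s,t]$, consider the linear span
$$\Pi=\mathcal K_u\cdot\mathcal K_u\cdot V_\epsilon\subset\mathrm{Sym}^2W\otimes V_{e-1}.$$
Choose a basis $w_0,\dots,w_n$ of $W$ and a monomial order. Let $n_i$ be the number of leading monomials of elements of $\mathcal K_u$ that involve $w_i$. Suppose that $q$ of the $n_i$ are nonzero. Then $\tau\le q\le\dim\mathcal K_u$.

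Nonempty finite sets of integers satisfy $|A+B|\ge|A|+|B|-1$. Counting leading monomials of products therefore gives
$$\dim\Pi\ge\sum_{i\le j,\ n_in_j>0}(n_i+n_j-1+\epsilon)=(q+1)\dim\mathcal K_u-(1-\epsilon)\binom{q+1}2 .$$
The right side is nondecreasing in the integer $q\le\dim\mathcal K_u$. Replacing $q$ by $\tau$ and using Step 1, we get
$$\dim\Pi\ge e\binom{\tau+1}2 .$$

An element $\sigma\in\mathrm{Sym}^2W\otimes V_{e-1}$ acts on polynomials on $W$ as a second-order differential operator with coefficients in $V_{e-1}$. Put
$$\Sigma=\{\sigma\in\Pi:\ (\sigma F)(g)=0,\ \text{ and }\ (\sigma F_i)(g)\,\beta=0\text{ for all }i\}.$$
The first condition takes values in $V_{(d-1)e-1}$. Each of the other $n+1$ takes values in $V^*_{2e-1}$. Condition $(\star)$ says that $\binom{\tau+1}2>3n+d+2$. Hence
$$\dim\Sigma\ge e\binom{\tau+1}{2}-(d-1)e-2e(n+1)>(n+1)e.\tag{10}$$

**Step 3: deforming $F$.** The space $\mathcal K_u$ is defined for every triple
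$$(F,g,\beta)\in\mathrm{Sym}^dW^*\times(W\otimes V_e)\times V_{de-2}^* .$$
Partition this affine space into finitely many smooth locally closed subvarieties on which $\dim\mathcal K_u$ is constant. On each of them the spaces $\mathcal K_u$ form a vector bundle. Since $F$ is general, every stratum is smooth over $\mathrm{Sym}^dW^*$ at all its points above $F$.

So for each $F'\in\mathrm{Sym}^dW^*$ there is a tangent vector $(F',g',\beta')$ to the stratum of our triple. Every $h\in\mathcal K_u$ extends along it, with some derivative $h'$. Differentiate the equations $\sum_jF_{ij}(g)h_j\beta=0$, multiply the $i$-th one by $\tilde h_i$ for some $\tilde h\in\mathcal K_u$, and sum over $i$. The term containing $h'$ vanishes, because $\tilde h\in\mathcal K_u$. For $\sigma=h\tilde h$, what remains is
$$(\sigma F')(g)\,\beta+\sum_ig_i'\,(\sigma F_i)(g)\,\beta+(\sigma F)(g)\,\beta'=0 .$$
Multiplying by $V_\epsilon$ and using linearity, this holds for all $\sigma\in\Pi$. For $\sigma\in\Sigma$, the last two terms vanish.

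Take $F'=\ell^d$ with $\ell\in W^*$, and view $\sigma$ as a quadratic form on $W^*$ with values in $V_{e-1}$. We obtain
$$\sigma(\ell)\,\ell(g)^{d-2}\beta=0\qquad\text{for all }\sigma\in\Sigma,\ \ell\in W^*.\tag{11}$$

**Step 4: cancelling factors.** Let $\varphi$ be the greatest common divisor of the elements of $\Sigma$. It is bihomogeneous. If it had positive degree in $\ell$, we would have $\dim\Sigma\le(n+1)e$, contrary to (10). So $\varphi\in V_a$ for some $a\le e-1$.

The common zero locus of the polynomials $\sigma/\varphi$ in $\mathbf P^n\times\mathbf P^1$ has codimension at least two. Hence, for general $\ell$, the binary forms $\sigma(\ell)/\varphi$ have no common zero. They have degree $e-1-a$, so by (R) they generate $V_{2e-2-a}$. Now (11) gives
$$\ell(g)^{d-2}\varphi\beta=0\quad\text{in }V^*_{2e-2-a}.$$
This holds for general $\ell$, hence for all $\ell$.

Choose coprime linear combinations $x,y$ of the $g_i$. Then the ideal $(x,y)^{d-2}$ kills $\varphi\beta\in V^*_{de-2-a}$. Applying (R) repeatedly, this ideal contains all forms of degree at least $(d-1)e-1$. Since $de-2-a\ge(d-1)e-1$, we get $\varphi\beta=0$.

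So $\alpha$ is killed by $s\varphi$, which has degree at most $e$. Since $X$ is smooth, the $F_i(g)$ have no common zero. So $\alpha$ is also killed by a form of degree $(d-1)e$ coprime to $s\varphi$. By (R), $\alpha=0$. This is a contradiction. ∎

## 5. Singularities of the Kontsevich space

Following Aizenbud and Avni, call a morphism *FRS* at a point if it is flat there and its fibre has rational singularities there. We use three standard results.

* (Elkik [E].) If $Z\to Z'$ is FRS at $z$ and $Z'$ has rational singularities, then $Z$ has rational singularities at $z$. By deformation to the tangent cone, a germ whose tangent cone has rational singularities has rational singularities.
* (Flenner and Watanabe [F], [W].) A normal Cohen–Macaulay affine cone has rational singularities if it does so away from the vertex and its $a$-invariant is negative.
* Gorenstein rational singularities are canonical [KM, §5.1].

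The next lemma is a quantitative case of the familiar principle that equations of high rank define mild singularities.

**Lemma 5.1.** *Let $A$ be a smooth variety, and let $\Phi:A\to\mathbf C^r$ be a morphism with $\Phi(z)=0$. Suppose that for every nonzero linear form $\alpha$ with $d(\alpha\Phi)_z=0$, the Hessian of $\alpha\Phi$ at $z$ has rank greater than $2r$. Then $\Phi^{-1}(0)$ has codimension $r$ and rational singularities at $z$.*

*Proof.* We use induction on $\dim A$. Let $d\Phi_z$ have rank $r-c$ and kernel $T$. If $c=0$, the fibre is smooth. Otherwise, restricting the Hessians to $T$ gives a $c$-dimensional space of quadratic forms. Each nonzero member has rank greater than $2r-2(r-c)=2c$. In particular $\dim T>2c$. Let $Z_0\subset T$ be their common zero scheme.

Let $0\ne v\in Z_0$, and choose an affine hyperplane $A'\subset T$ through $v$ that misses $0$. Near $v$, the scheme $Z_0$ is isomorphic to $\mathbf G_m\times(Z_0\cap A')$. If one of our quadrics restricted to $A'$ is critical at $v$, then $v$ lies in its radical, by Euler's identity. The Hessian of the restriction then has the same rank as the quadric. By induction, $Z_0\setminus\{0\}$ has codimension $c$ and rational singularities.

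So $Z_0$ is a complete intersection of dimension at least two, and it is normal. Its $a$-invariant is $2c-\dim T<0$. Hence it has rational singularities. The $r-c$ linear and $c$ quadratic initial forms of the equations of $\Phi^{-1}(0)$ thus form a regular sequence. Therefore $Z_0$ is the tangent cone of $\Phi^{-1}(0)$ at $z$, and the lemma follows. ∎

From now on assume $(\star)$. Let $X$ be general, so that Proposition 4.1 holds in all degrees up to $e$.

**Lemma 5.2.** *Let $f:\mathbf P^1\to X$ have degree $e'\le e$, and let $q\in\mathbf P^1$.*

1. *The map $\mathrm{ev}_q:\mathrm{Mor}(\mathbf P^1,X)\to X$ is FRS at $f$, of relative dimension $\iota e'$.*
2. *Let $x_1,x_2$ be functions on an étale neighbourhood of $f$ that vanish at $f$ and have independent differentials on $H^0(f^*T_X(-q))$. Then they cut out, in the fibre of $\mathrm{ev}_q$, a subscheme of codimension two with rational singularities at $f$.*

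*Proof.* The case $e'=0$ is trivial. Otherwise take $q=\{s=0\}$, and lift $f(q)$ to $w\in W$. The fibre is the base-point-free part of the zero scheme of
$$\Phi:W\otimes V_{e'-1}\to V_{de'-1},\qquad \Phi(h)=F(g)/s,\quad g=wt^{e'}+sh .$$
The function $\alpha\Phi$ is critical exactly when $F_i(g)\alpha=0$ for all $i$. Its Hessian is the form in Proposition 4.1. By Lemma 5.1, the fibre has rational singularities and dimension $\iota e'$.

The scheme $\mathrm{Mor}(\mathbf P^1,X)$ is locally cut out by $de'+1$ equations in a smooth variety of dimension $(n+1)e'+n$. The fibre dimension forces it to be a local complete intersection of dimension $\iota e'+n-1$. Hence $\mathrm{ev}_q$ is flat.

For (2), apply Lemma 5.1 to $(\Phi,x_1,x_2)$, with $r=de'+2$. A critical linear combination cannot involve $x_1$ or $x_2$, because $\ker d\Phi=H^0(f^*T_X(-q))$. ∎

### The stack

Let $f:C\to X$ be a stable map of degree $e$, and choose $q_0\in C$. Order the components $C_1,C_2,\dots$ by nondecreasing distance from $q_0$ in the tree $C$. Let $q_i$ be the point of $C_i$ nearest to $q_0$. The restriction map
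$$\mathrm{Mor}(C_1\cup\dots\cup C_i,X)\to\mathrm{Mor}(C_1\cup\dots\cup C_{i-1},X)\tag{12}$$
is a base change of $\mathrm{ev}_{q_i}$. (For $i=1$ the target is $X$.) By Lemma 5.2 and Elkik's theorem, $\mathrm{Mor}(C,X)$ has rational singularities at $f$, and has the expected dimension $\iota e+n-1$.

Near $f$, this scheme is the fibre over $C$ of the map from $\overline{\mathcal M}_e(X)$ to the smooth stack $\mathfrak M_0$ of prestable genus zero curves. Now $\overline{\mathcal M}_e(\mathbf P^n)$ is smooth over $\mathfrak M_0$, and $\overline{\mathcal M}_e(X)$ is locally cut out in it by $de+1$ equations. So $\overline{\mathcal M}_e(X)$ is a local complete intersection, and it is FRS over $\mathfrak M_0$. Elkik's theorem, applied on smooth charts, shows that it has rational singularities. They are Gorenstein, hence canonical.

### The coarse space

Let $Z$ be the henselian local chart of $\overline{\mathcal M}_e(X)$ at $f$. The coarse space is locally $Z/\mathrm{Aut}(f)$. The next lemma plays the role of the Reid–Tai criterion on the singular scheme $Z$.

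**Lemma 5.3.** *For $1\ne\gamma\in\mathrm{Aut}(f)$, there are functions $x_1,x_2$ on $Z$ and a root of unity $\zeta\ne1$ such that $\gamma^*x_1=\zeta x_1$, $\gamma^*x_2=\zeta^{-1}x_2$, and $(x_1,x_2):Z\to\mathbf A^2$ is FRS at the closed point.*

*Proof.* There is a non-contracted component $C'$ that $\gamma$ does not fix pointwise. Otherwise $\gamma$ would fix all leaves of the dual tree, hence all nodes. By stability it would then fix every contracted component pointwise too.

The automorphism $\gamma$ preserves a component or a node, so it has a fixed point. Take this point as $q_0$. Order the components so that $C'$ comes last in its $\gamma$-orbit.

Let $b$ be the length of this orbit, and let $\rho$ be the order of $\gamma^b$ on $C'$. Then $b\rho\ge2$. Choose a coordinate $z$ on $C'$ in which the point nearest to $q_0$ is $\infty$ and $\gamma^b(z)=\xi z$, with $\xi$ a primitive $\rho$-th root of unity. Then $f|_{C'}(z)=h(z^\rho)$ for some $h:\mathbf P^1\to X$ of degree $e'\ge1$. Fix a general point $z_0\in C'$.

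The bundle $h^*\widehat T\subset W\otimes\mathcal O(e')$ has degree $\iota e'$, so it has at least $\iota$ positive summands. Hence the values at $z_0^\rho$ of sections of $h^*T_X(-\infty)$ span a space $T^+$ of dimension at least $\iota-1\ge3$. Choose local functions $u_0,u_1,u_2$ on $X$, vanishing at $f(z_0)$, such that:

* $du_0$ is nonzero on the tangent line of $f(C')$;
* $du_1$ and $du_2$ vanish on that line and are independent on $T^+$.

The equation $u_0=0$ defines sections $P_j$ of the universal curve over $Z$ through the points $\gamma^j(z_0)$, for $j\in\mathbf Z/b\rho$. They are permuted cyclically by $\gamma$. Let $\zeta$ be a primitive $b\rho$-th root of unity, and set
$$x_1=\sum_j\zeta^{j}u_1(P_j),\qquad x_2=\sum_j\zeta^{-j}u_2(P_j),$$
where $u_1,u_2$ are pulled back by the universal map. These functions have the required eigenvalues.

On $\mathrm{Mor}(C,X)$, they depend only on the restrictions of the map to $C'$ and to earlier components. For $v\in H^0(C',f^*T_X(-\infty))$,
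$$dx_1(v)=\sum_{l=0}^{\rho-1}\zeta^{bl}du_1\big(v(\xi^lz_0)\big),\qquad dx_2(v)=\sum_{l=0}^{\rho-1}\zeta^{-bl}du_2\big(v(\xi^lz_0)\big).$$
The motion of the $P_j$ contributes nothing, since $du_1$ and $du_2$ kill the tangent line.

Take $v=z^av_0(z^\rho)$, where $0\le a<\rho$ and $v_0\in H^0(h^*T_X(-\infty))$. Choose $a$ with $\xi^a\zeta^b=1$, and choose $v_0$ on whose value at $z_0^\rho$ the pair $(du_1,du_2)$ equals $(1,0)$. Then $dx_1(v)\ne0$ and $dx_2(v)=0$. The symmetric choice shows that $dx_1$ and $dx_2$ are independent.

Apply Lemma 5.2(2) at the step of the tower (12) that adds $C'$, and Lemma 5.2(1) at all other steps. It follows that $\{x_1=x_2=0\}$ has codimension two and rational singularities in $\mathrm{Mor}(C,X)$. As before, $\{x_1=x_2=0\}\subset Z$ is then FRS over $\mathfrak M_0$. So it has codimension two in $Z$ and has rational singularities. Since $Z$ is Cohen–Macaulay, $(x_1,x_2)$ is flat. ∎

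The fixed locus of $\gamma$ lies in $\{x_1=x_2=0\}$. So $Z\to Z/\mathrm{Aut}(f)$ is étale in codimension one.

Let $E$ be a divisor over $Z/\mathrm{Aut}(f)$. Let $E'$ be a divisor over $Z$ lying above it, with ramification index $r$. Their log discrepancies satisfy $A(E)=A(E')/r$. We must show that $A(E')\ge r$. For $r=1$ this holds because $Z$ is canonical.

For $r>1$, let $\gamma$ generate the inertia group of $E'$, and take $x_1,x_2$ as in Lemma 5.3. For every $N\ge1$, the cover $\{y_1^N=x_1,\ y_2^N=x_2\}$ of $Z$ is FRS over the $(y_1,y_2)$-plane and is Gorenstein. So it is canonical. By [KM, Proposition 5.20], the pair $(Z,(1-\frac1N)\,\mathrm{div}(x_1x_2))$ is klt. Letting $N\to\infty$ gives
$$A(E')\ge\mathrm{ord}_{E'}(x_1x_2).$$
The function $x_1x_2$ is $\gamma$-invariant and vanishes on the centre of $E'$. So its order along $E'$ is a positive multiple of $r$. Hence $\overline M_e(X)$ has canonical singularities.

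## 6. Proofs of Theorems C and A

**End of the proof of Theorem C.** Write $M=\overline M_e(X)$. The stack and the coarse space agree in codimension one. So Starr's computation of the canonical class [S, §10] gives
$$K_M\sim_{\mathbf Q}\frac{\mu}{2e}\,\mathcal H+\sum_{1\le j\le e/2}\Big(\frac{\iota\, j(e-j)}{2e}-2\Big)\Delta_j ,$$
where $\Delta_j$ is the boundary divisor of maps with components of degrees $j$ and $e-j$. (Compare (3) and (4).) Condition $(\star)$ implies $\iota>8$, so all boundary coefficients are positive.

If $\mu>0$, then $K_M$ is big. Since $M$ has canonical singularities, it is of general type.

For $\mu\le0$ we use curves that avoid the boundary, in the spirit of [dJS2]. Let $Q$ be the closure of the irreducible variety $\mathrm{Mor}_e(\mathbf P^1,X)$ in the projective space of $W\otimes V_e$. It has dimension $\iota e+n-1$. The tuples in $Q$ whose greatest common divisor has degree $j\ge1$ form a set of dimension at most $\iota(e-j)+n-1+j$. So they have codimension at least two.

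The map $\mathrm{Mor}_e(\mathbf P^1,X)\to\overline{\mathcal M}_e(X)$ is smooth. So the maps that are singular points of the stack, or that have nontrivial automorphisms, also have codimension at least two in $Q$.

A general complete intersection curve $B\subset Q$ therefore maps into the smooth locus of $M$ and misses the boundary. Its image is a curve through a general point, so $\mathcal H\cdot B>0$. Also $K_M\cdot B=\frac\mu{2e}\mathcal H\cdot B$.

If $\mu<0$, these curves have negative canonical degree. So $M$ is uniruled, by the Miyaoka–Mori criterion [MM].

If $\mu=0$, then $K_M$ is $\mathbf Q$-effective, so the Kodaira dimension is nonnegative. The curve $B$ meets every divisor of $Q$, while $K_M\cdot B=0$. So every pluricanonical divisor is supported on the boundary. No pluricanonical system can then move, and the Kodaira dimension is $0$. ∎

**Proof of Theorem A.** Suppose first that $d^2+d>2n+2$. Then $d^2>n+1$, and
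$$\mu=(e-1)(d^2-n-1)+(d^2+d-2n-2)>0 .$$
Theorem B(2) shows that $R_e(X)$ is of general type.

Now suppose that $d^2+d\le2n+2$. If $d\le11$, then $n\ge68$ gives $\tau\ge21$, so $\tau(\tau-5)\ge336>26d+22$. If $d\ge12$, then $\tau\ge\frac12d(d-7)-4\ge2d+2$, so $\tau(\tau-5)\ge42(d+1)>26d+22$. In both cases $(\star)$ holds, and Theorem C applies. ∎

## References

* [B] R. Beheshti, *Nonuniruledness results for spaces of rational curves in hypersurfaces*, Algebra Number Theory 6 (2012); arXiv:0901.4565.
* [BR] R. Beheshti, E. Riedl, *Positivity results for spaces of rational curves*, Algebra Number Theory 14 (2020).
* [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
* [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
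* [C] H. Clemens, *Curves on generic hypersurfaces*, Ann. Sci. École Norm. Sup. 19 (1986).
* [CR] I. Coskun, E. Riedl, *Normal bundles of rational curves on complete intersections*, Commun. Contemp. Math. 21 (2019); arXiv:1705.08441.
* [dJS1] A. J. de Jong, J. Starr, *Low degree complete intersections are rationally simply connected*, preprint, 2006.
* [dJS2] A. J. de Jong, J. Starr, *Higher Fano manifolds and rational surfaces*, Duke Math. J. 139 (2007).
* [E] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).
* [F] H. Flenner, *Rationale quasihomogene Singularitäten*, Arch. Math. 36 (1981).
* [G] J. Glas, *Canonical singularities on moduli spaces of rational curves via the circle method*, arXiv:2405.16648.
* [GH] J. Glas, M. Hase-Liu, *Terminal singularities of the moduli space of curves on low degree hypersurfaces and the circle method*, arXiv:2412.14923.
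* [GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).
* [HS] J. Harris, J. Starr, *Rational curves on hypersurfaces of low degree, II*, Compos. Math. 141 (2005).
* [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.
* [Mi] Y. Miyaoka, *Deformations of a morphism along a foliation and applications*, Proc. Sympos. Pure Math. 46 (1987).
* [MM] Y. Miyaoka, S. Mori, *A numerical criterion for uniruledness*, Ann. of Math. 124 (1986).
* [RY] E. Riedl, D. Yang, *Kontsevich spaces of rational curves on Fano hypersurfaces*, J. Reine Angew. Math. 748 (2019).
* [S] J. Starr, *The Kodaira dimension of spaces of rational curves on low degree hypersurfaces*, arXiv:math/0305432.
* [V] C. Voisin, *On a conjecture of Clemens on rational curves on hypersurfaces*, J. Differential Geom. 44 (1996).
* [W] K.-i. Watanabe, *Rational singularities with $k^\times$-action*, in Commutative Algebra (Trento, 1981), Dekker, 1983.
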